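\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

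\title[A sharp quantitative $K(\pi,1)$ theorem]{A sharp quantitative $K(\pi,1)$ theorem\\ for affine Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $K(\pi,1)$ property of affine Artin groups holds with optimal bounds: in the universal cover of the Salvetti complex, bounded sets admit uniformly Lipschitz contractions, and cycles of all dimensions satisfy the Euclidean isoperimetric inequality.
The proof combines dual Garside structures with a quasimorphism that measures displacement along the Coxeter axis.
In particular: affine Artin groups of rank at least two have quadratic Dehn function; all affine Artin groups are bicombable; the braided crystallographic groups of McCammond and Sulway are semihyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

The $K(\pi,1)$ conjecture predicts that the orbit configuration space $Y_W$ of a Coxeter group $W$ has a contractible universal cover.
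It was proved by Deligne for finite $W$ \cite{Del}, and by Paolini and Salvetti for affine $W$ \cite{PS}.
A proof for all $W$ appears in a recent preprint of OpenAI \cite{Ope}.
These theorems state that every sphere in the universal cover can be filled, without saying how large the filling has to be.

In this paper we determine the size of the fillings in the affine case.
Let $X$ be a finite simplicial complex homotopy equivalent to $Y_W$, such as a triangulation of the Salvetti complex.
Give its universal cover $\tilde X$ the path metric in which all simplices are regular with unit edges.
Write $|z|$ for the $\ell^1$-norm of a simplicial chain $z$.

\begin{mainthm}[Theorems \ref{thm:contraction} and \ref{thm:filling}]
Let $W$ be an affine Coxeter group of rank $n$. There is a constant $\gamma$ with the following properties.
\begin{enumerate}[(i)]
\item Every non-empty bounded set $B\subseteq\tilde X$ admits a homotopy $\Psi\colon B\times[0,1]\to\tilde X$, from a constant map to the inclusion, such that
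\[ d(\Psi(x,s),\Psi(x',s'))\le\gamma\,\big(d(x,x')+|s-s'|\diam B\big). \]
\item For $k\ge1$, every integral simplicial $k$-cycle $z$ of $\tilde X$ bounds a chain of norm at most $\gamma\,|z|^{(k+1)/k}$. The exponent is optimal for $1\le k\le n-1$.
\item If $n\ge2$, the Dehn function of the Artin group $G_W$ is quadratic.
\end{enumerate}
\end{mainthm}

Here the rank is the dimension of the Euclidean space on which $W$ acts. It is also the dimension of the Salvetti complex, which therefore has no non-zero lifted $k$-cycles for $k\ge n$.

For spherical Artin groups, such bounds follow from biautomaticity \cite{Cha}.
The affine groups of type $\tilde A_n$ and $\tilde C_n$ are closely related to mapping class groups of punctured spheres, and they are automatic \cite{CP,CC,Mos}; see also \cite{Hae}.
A quadratic Dehn function is known for all Artin groups of dimension two \cite{HO}, including $\tilde G_2$.
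To our knowledge, even part (iii) is new for the types $\tilde D_n$ and $\tilde E_n$.
Our argument treats all types at once. It uses the theorem of \cite{PS} as an input, and does not use \cite{Ope}.

\subsection{Outline of the proof and open questions}

McCammond and Sulway embedded $G_W$ in a Garside group $\CC$ whose Garside element is a Coxeter element $w$ \cite{MS}.
Normal forms in $\CC$ do not directly give a combing, because there are infinitely many simple elements.
A \emph{vertical} simple element has a height along the Coxeter axis, and its word length grows with this height.
The main problem is to control the changes of height along a normal form.

We first show that the drift in height of a vertical element, as it slides along a word of horizontal reflections, is given by a quasimorphism up to an error that does not depend on the length of the word (Theorem \ref{thm:transport}).
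This yields a real-valued projection of $\CC$ for every coset of the factorable subgroup $\F$.
Along a normal form, each projection is coarsely constant except at one explicit time (Proposition \ref{prop:normal}).
At that time we insert a power of $w$ into the path.
After a reparametrization and a retraction onto $G_W$, we obtain a bicombing.

Several ideas are borrowed.
Normal forms modulo the Garside element were studied by Bestvina \cite{Bes}.
Our projections imitate the annular projections of Masur and Minsky \cite{MM}, and Corollary \ref{cor:behrstock} is an analog of Behrstock's inequality \cite{Beh}.
Quasimorphisms play a similar role for extra-large Artin groups in \cite{HMS}.
The reparametrization is inspired by the quasi-trees of \cite{BBF} and by the wall-counting metrics of \cite{PSZ}.

We do not prove that affine Artin groups are biautomatic.
Nor do we prove that our paths remain quasi-geodesics after the retraction onto $G_W$, which would make $G_W$ semihyperbolic.

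\subsection{Summary of additional contributions}

The Main Theorem is deduced from the following group-theoretic statement (see Definition \ref{def:bicombing}).

\begin{thmA}[Theorem \ref{thm:artin}]
Every affine Artin group has a Lipschitz bicombing.
\end{thmA}

For the ambient Garside groups we obtain a little more.

\begin{thmB}[Theorem \ref{thm:crystallographic}]
The braided crystallographic group of every irreducible affine Coxeter group of rank at least two is semihyperbolic.
\end{thmB}

\subsection{Structure of this paper}

Section \ref{sec:background} collects the results that we quote.
Section \ref{sec:heights} introduces heights and the quasimorphism.
Sections \ref{sec:projections} and \ref{sec:paths} construct the projections and the paths.
Theorems A and B are proved in Section \ref{sec:bicombings}, and the Main Theorem in Section \ref{sec:main}.

\section{Background}
\label{sec:background}

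Until the end of Section \ref{sec:bicombings}, unless stated otherwise, $W$ is an irreducible affine Coxeter group of rank $n\ge2$ and $w$ is a Coxeter element.
We write $A\approx B$, or $A=B+O(1)$, if $|A-B|$ is bounded by a constant that depends only on $W$, $w$, and choices made once and for all.

\subsection{Bicombings}

\begin{definition}
\label{def:bicombing}
Let $\Gamma$ be a finitely generated group with word metric $d$.
A \emph{Lipschitz bicombing} is a map $\sigma\colon\Gamma\times\Gamma\times\N\to\Gamma$ such that, for some constant $L$:
\begin{enumerate}[(i)]
\item $\sigma(gx,gy,t)=g\,\sigma(x,y,t)$ for all $g\in\Gamma$;
\item $\sigma(x,y,0)=x$, and $\sigma(x,y,t)=y$ for $t\ge L\,d(x,y)$;
\item $d(\sigma(x,y,t),\sigma(x',y',t'))\le L\,(d(x,x')+d(y,y')+|t-t'|)$.
\end{enumerate}
\end{definition}

It is enough to check (iii) when one variable changes by one step.
If the paths $\sigma(x,y,\cdot)$ are also uniform quasi-geodesics from $x$ to $y$, then $\Gamma$ is \emph{semihyperbolic} \cite{AB}.

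\subsection{Braided crystallographic groups}

We follow the terminology of \cite{MS,PS}.
The dual Artin group $W_w$ is isomorphic to $G_W$ \cite[Theorem C]{MS}, and we denote it by $G$.
Let $\CC=C_w$, $\F=F_w$, and $\D=D_w$ be the interval groups of the crystallographic, factorable, and diagonal groups.
Set $\varphi(x)=w^{-1}xw$. We need the following facts.

\begin{enumerate}[(C1)]
\item The group $\CC$ is a Garside group, in the sense of \cite{Dig}, with Garside element $w$ \cite[Theorem 8.10]{MS}.
Thus it is a lattice for a left-invariant order $\le$, which is preserved by $\varphi$, and every element lies between two powers of $w$.
The \emph{simple} elements are those with $1\le s\le w$.
The weight is a homomorphism to a discrete subgroup of $\R$, positive on every $x>1$.

\item A simple element is either \emph{periodic}, meaning that it belongs to the finite factorable interval, or \emph{vertical}, meaning that it is a vertical elliptic element of $[1,w]^W$.
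The periodic ones generate $\F$, and an elliptic periodic element is a product of horizontal reflections.
The vertical ones form finitely many $\varphi$-orbits, all infinite \cite[Lemma 7.2 and Corollary 7.7]{PS}.

\item If a simple element is a product of simple elements, one of which is vertical, then all the factors are elliptic elements of $[1,w]^W$ and their reflection lengths add up \cite[Lemma 7.1]{PS}.

\item $\CC$ is the amalgamated product $G*_{\D}\F$ \cite[Theorem 9.6]{MS}.

\item $\F=\F_1\times\dots\times\F_q$ is a product of annular braid groups, one for each horizontal component \cite[Sections 3--4 and Proposition 7.6]{MS}.
Explicitly, $\F_\nu=H_\nu\rtimes\langle w_\nu\rangle$, where $H_\nu$ is the Artin group of type $\tilde A_{p_\nu-1}$ generated by the horizontal reflections of that component.
The standard generators of $H_\nu$ are the reflections in the walls of the horizontal prism, and $w_\nu$ permutes them cyclically.
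We have $w=w_1\dotsm w_q$ and $\D=(H_1\times\dots\times H_q)\rtimes\langle w\rangle$ \cite[Section 6]{PS}.
The exponent of $w_1$ is a homomorphism $\epsilon\colon\F\to\Z$, with values $0$ or $1$ on periodic simple elements.
\end{enumerate}

Fix $N>0$ such that $\varphi^N$ fixes all periodic simple elements.

\begin{lemma}
\label{lem:sublattice}
The fixed subgroup of $\varphi^N$ is $\F$. In particular, $\F$ is a sublattice of $\CC$.
Every $f\in\F$ with $f\ge1$ is a product of periodic simple elements.
\end{lemma}

\begin{proof}
If $x>1$ is fixed by $\varphi^N$, then so is the non-trivial simple element $x\wedge w$, which is periodic by (C2).
By induction on the weight, $x$ is a product of periodic simple elements.
Any fixed element becomes positive after multiplication by a power of $w$.
\end{proof}

For $f\ge1$ and $u$ simple, set $f\bs u=f^{-1}(f\vee u)$.
This element is simple, and $(ff')\bs u=f'\bs(f\bs u)$.

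Let $\inf(x)$ be the largest $k$ with $w^k\le x$, and $\sup(x)$ the smallest $k$ with $x\le w^k$.
Then $\ell(x,y)=\sup(x^{-1}y)-\inf(x^{-1}y)$ is a left-invariant pseudometric, which vanishes on the cosets $x\langle w\rangle$.
Let $\Sigma$ consist of the periodic simple elements and of one element from each $\varphi$-orbit of vertical simple elements.
This finite set generates $\CC$, and $d$ denotes the associated word metric. Notice that $\ell\le d$.

\subsection{Tame hereditary algebras}
\label{sec:tame}

There is a tame hereditary algebra $\Lambda$ whose Weyl group, acting on $K_0(\Lambda)$, is $W$, and whose Coxeter transformation is $w^{\pm1}$.
Denote by $\chi$ the Euler form and by $\delta$ the minimal positive imaginary root.
For a module $M$, let $M^\perp$ consist of the modules $V$ with $\Hom(M,V)=0=\Ext^1(M,V)$.
Replacing $\Lambda$ by its opposite algebra if necessary, we have the following (see \cite{IT,IS,HK} for (R1), and \cite{DR} for the rest).

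\begin{enumerate}[(R1)]
\item The reflections in $[1,w]^W$ correspond to the exceptional modules, through their roots.
Each $u\in[1,w]^W$ determines a subcategory $\WW(u)$, closed under extensions and direct summands, whose exceptional modules are those of the reflections below $u$.
This assignment preserves the order, and $\WW(w)$ contains all modules.
If $c=ht$ is a reduced factorization in $[1,w]^W$, and $h$ is the reflection of $M$, then $\WW(t)=\WW(c)\cap M^\perp$.

\item The linear form $\rk=\chi(\cdot,\delta)=-\chi(\delta,\cdot)$ is $w$-invariant.
For a suitable choice of $N$ we have $w^Nx-x=c_0\rk(x)\,\delta$ with $c_0\ne0$.
An indecomposable module is preprojective, regular, or preinjective according to whether $\rk$ is positive, zero, or negative.
There are no non-zero maps from a later class to an earlier one.
The indecomposable preprojective modules are exceptional, and their classes are the positive real roots with $\rk>0$.
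A reflection is horizontal if and only if $\rk$ vanishes on its root.

\item The regular modules form an abelian category, which is a direct sum of tubes.
In a tube of rank $p\ge2$, the simple objects $S_i$ ($i\in\Z/p$) are permuted cyclically by $w$ in $K_0(\Lambda)$, and $\sum_i[S_i]$ is a positive multiple of $\delta$.
We have $\Ext^1(S_i,S_j)=0$ unless $i=j+1$, and $\chi(S_{j+1},S_j)=-\chi(S_j,S_j)$ is independent of $j$.
The exceptional regular modules are the uniserial objects $M_{j,l}$ of these tubes, with factors $S_j,\dots,S_{l-1}$, where $0<l-j<p$.
\end{enumerate}

Write $h_{j,l}$ for the reflection of $M_{j,l}$.
The classes $[S_i]$ form a simple system of type $\tilde A_{p-1}$, so the tubes of rank at least two correspond to the horizontal components, with $p=p_\nu$.
The hyperplanes of the $h_{j,l}$ come in parallel pairs, and the strips between them intersect in the chamber of this simple system.
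By \cite[Corollary 3.27]{PS}, that chamber is the horizontal prism.
Hence the $h_{j,j+1}$ are the standard generators of $H_\nu$.

If $0<l-j<p-1$, then $S_l\in M_{j,l}^\perp$, so $h_{j,l}h_{l,l+1}\in[1,w]^W$ by (R1).
A Hurwitz move gives the relation
\begin{equation}
\label{eq:hurwitz}
h_{j,l+1}=h_{j,l}\,h_{l,l+1}\,h_{j,l}^{-1}\qquad\text{in }\F.
\end{equation}

\section{Heights of vertical elements}
\label{sec:heights}

\subsection{Heights}

Take a linear form on $K_0(\Lambda)$ which does not vanish on $\delta$, and sum its translates by $1,w,\dots,w^{N-1}$.
By (R2), after rescaling we get a real linear form $\deg$ such that
\[ \deg(w^{-1}x)=\deg(x)-\rk(x). \]
In particular, $\deg$ is constant on the simple objects of each tube.

The \emph{height} of a vertical reflection with root $\alpha$ is $\deg(\alpha)/\rk(\alpha)$.
For a vertical simple element $u$, let $\hgt(u)$ be the smallest height of a vertical reflection below $u$. Then
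\[ \hgt(\varphi(u))=\hgt(u)-1. \]
The interval $[1,u]$ is finite, and there are finitely many $\varphi$-orbits of vertical elements. Therefore
\begin{equation}
\label{eq:divisor}
\hgt(u')\approx\hgt(u)\quad\text{whenever $u'\le u$ are both vertical.}
\end{equation}

\subsection{Rotation numbers}

Fix a horizontal component $\nu$, and let $p=p_\nu$.
For a reflection $h=h_{j,l}$ of this component, define $\rho_h\colon\Z\to\Z$ by
\[ \rho_h(i+mp)=l+mp\qquad(j\le i\le l,\ m\in\Z), \]
and by $\rho_h(i)=i$ on the remaining integers.
If $h$ is a horizontal reflection of another component, let $\rho_h$ be the identity.

\begin{lemma}
\label{lem:rotation}
There is a quasimorphism $\rot_\nu\colon\F\to\R$ such that, for every product $f=h_1\dotsm h_m$ of horizontal reflections and every $i\in\Z$,
\[ \rho_{h_m}\circ\dots\circ\rho_{h_1}(i)-i\approx\rot_\nu(f). \]
\end{lemma}

\begin{proof}
We use the Nielsen--Thurston action (see \cite{SW}).
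Let $A$ be an annulus with $p$ equally spaced punctures on its core circle, endowed with a hyperbolic metric with cusps and geodesic boundary.
Fix a lift $\beta$ of the inner boundary to the universal cover of $A$.
The boundary circle of the compactified universal cover, minus $\bar\beta$, is a line.
A mapping class that fixes $\partial A$ pointwise has a unique lift that fixes $\beta$ pointwise.
This lift acts on the line by an increasing homeomorphism, which commutes with the deck translation along $\beta$.

Lift, starting from $\beta$, the radial segments that end at the punctures and one radial segment across $A$ between each pair of consecutive punctures.
Their endpoints alternate on the line.
Identify the line with $\R$ so that the former are the integers, the latter are points $b_i\in(i,i+1)$, and the deck translation is $x\mapsto x+p$.

By (C5) we get a right action of $\F$ on $\R$: the generator $h_{j,j+1}$ acts as a half twist that exchanges the punctures $j$ and $j+1$, the element $w_\nu$ pushes all punctures by one step, and the other factors act trivially.
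We choose the direction of the half twists so that $j\cdot h_{j,j+1}=j+1$.
The element $h_{j,j+1}$ fixes the integers $i\not\equiv j,j+1$ and the points $b_i$ with $i\not\equiv j$ modulo $p$.

By \eqref{eq:hurwitz} and induction on $l$, the reflection $h=h_{j,l}$ fixes the integers outside $[j,l]+p\Z$, fixes $b_i$ for $i$ outside $[j,l-1]+p\Z$, and sends $j$ to $l$.
For $j\le i\le l$ we deduce $i\cdot h\ge l$ and $b_i\cdot h\le b_l$. Hence, for all $i\in\Z$,
\[ [i,b_i]\cdot h\subseteq[\rho_h(i),b_{\rho_h(i)}]. \]
These inclusions can be composed, so $i\cdot f$ is within distance $1$ of $\rho_{h_m}\circ\dots\circ\rho_{h_1}(i)$.
Now set $\rot_\nu(f)=0\cdot f$ for all $f\in\F$.
The action is increasing and commutes with translation by $p$, so $|x\cdot f-x-\rot_\nu(f)|\le p$ for every $x\in\R$.
This proves both claims.
\end{proof}

\subsection{Sliding along horizontal words}

For a preprojective module $V$ and a tube of rank $p\ge2$, define
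\[ m_i(V)=-\chi(S_i,V)/\chi(S_i,S_i)\qquad(i\in\Z/p). \]
These numbers are non-negative because $\Hom(S_i,V)=0$.
By (R3), their sum is $e\rk(V)$, where $e>0$ depends only on the tube.
We regard them as a distribution of mass on $\Z/p$.

\begin{lemma}
\label{lem:extension}
Let $c=ht$ be a reduced factorization in $[1,w]^W$ with $h=h_{j,l}$, and let $V\in\WW(c)$ be preprojective.
There is a preprojective module $V'\in\WW(t)$ such that $\rk V'=\rk V$ and
\[ \deg V'-\deg V=\deg(S_0)\sum_{i=0}^{p-1}m_i(V)\,(\rho_h(i)-i). \]
In the tube of $h$, the distribution of $V'$ is the push-forward of that of $V$ by $\rho_h$. In the other tubes it is unchanged.
\end{lemma}

\begin{proof}
Let $M=M_{j,l}$, and form the universal extension $0\to V\to V''\to M^m\to0$.
Since $M$ is exceptional and $\Hom(M,V)=0$, we have $V''\in\WW(c)\cap M^\perp=\WW(t)$.
By (R2), $V''$ has no preinjective summand, so $V''=V'\oplus Y$ with $V'$ preprojective and $Y$ regular.
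The kernel of $Y\to M^m$ is regular and embeds in $V$, so it is zero.
Therefore $[V']=[V]+\sum_{i=j}^{l-1}k_i[S_i]$ for some integers $k_i$. Set $k_i=0$ for the other classes modulo $p$.

By (R3), we have $m_i(V')=m_i(V)-k_i+k_{i-1}$.
Since $\chi(M,V')=0$ and the masses are non-negative, $m_i(V')=0$ for $j\le i<l$.
Thus $k_i=m_j(V)+\dots+m_i(V)$ in this range, and $\sum_ik_i=\sum_{i=j}^{l-1}m_i(V)(l-i)$.
All the assertions follow.
\end{proof}

The next result is the key estimate. Its error term does not depend on $f$.

\begin{theorem}
\label{thm:transport}
There is a homogeneous quasimorphism $\phi\colon\F\to\R$, with $\phi(w)=1$, that has the following property.
Let $f\in\F$ with $f\ge1$, and let $u$ be a vertical simple element such that $f\bs u$ is vertical.
Then $\epsilon(f)=0$ and
\[ \phi(f)+\hgt(f\bs u)\approx\hgt(u). \]
\end{theorem}

\begin{proof}
Write $f=h_1\dotsm h_m$ as a product of periodic simple elements, and set $t_0=u$ and $t_i=h_i\bs t_{i-1}$.
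If some $t_i$ belonged to $\F$, then so would $t_m=f\bs u$, by Lemma \ref{lem:sublattice}.
Hence every $t_i$ is vertical.
The product $c_i=h_it_i=h_i\vee t_{i-1}$ is simple, so $h_i$ is elliptic by (C3).
Refining the factorization of $f$, we can assume that every $h_i$ is a horizontal reflection. In particular, $\epsilon(f)=0$.
Again by (C3), $c_i=h_it_i$ is a reduced factorization in $[1,w]^W$, and $t_{i-1}\le c_i$ in $[1,w]^W$.

The powers of $\varphi^N$ fix every $h_i$ and shift all heights by a common amount.
By (R2), after applying one of them we can assume that $\WW(u)$ contains an indecomposable preprojective module $V_0$.
Lemma \ref{lem:extension} successively gives preprojective modules $V_i\in\WW(t_i)$, all with the same value of $\rk$.
The ratio $\deg V_m/\rk V_m$ is a weighted average of heights of vertical reflections below $t_m$.
So \eqref{eq:divisor} gives
\[ \hgt(f\bs u)-\hgt(u)\approx(\deg V_m-\deg V_0)/\rk V_0. \]

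In each tube, the displacements of Lemma \ref{lem:extension} telescope.
The contribution of the $\nu$-th tube to $\deg V_m-\deg V_0$ is therefore
\[ \deg(S_0)\sum_{i=0}^{p-1}m_i(V_0)\,\big(\rho_{h_m}\circ\dots\circ\rho_{h_1}(i)-i\big). \]
By Lemma \ref{lem:rotation}, this is $\rk(V_0)\,(\kappa_\nu\rot_\nu(f)+O(1))$, where $\kappa_\nu=e\deg(S_0)$ depends only on the tube. Thus
\[ \hgt(f\bs u)-\hgt(u)\approx\sum_\nu\kappa_\nu\rot_\nu(f). \]
Let $\phi_0$ be the homogenization of $-\sum_\nu\kappa_\nu\rot_\nu$, which differs from it by a bounded function.
Then $\phi=\phi_0+(1-\phi_0(w))\,\epsilon$ has the required properties.
\end{proof}

\section{Projections to the factorable group}
\label{sec:projections}

For $x\in\CC$, the set $\{f\in\F\mid f\le x\}$ is non-empty, closed under joins, and of bounded-above weight.
So it has a greatest element $r(x)$.
If $x\notin\F$, set $u(x)=r(x)^{-1}x\wedge w$.
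By maximality of $r(x)$, this element is vertical, and so are all its non-trivial divisors.

\begin{definition}
The \emph{level} and the \emph{projection} of $x\in\CC$ are
\[ \lambda(x)=\epsilon(r(x)),\qquad
\pi(x)=\begin{cases}\phi(x)&\text{if }x\in\F\\ \phi(r(x))+\hgt(u(x))&\text{otherwise.}\end{cases} \]
For $a\in\CC$, set $\lambda_a(x)=\lambda(a^{-1}x)$ and $\pi_a(x)=\pi(a^{-1}x)$.
\end{definition}

The map $r$ preserves meets, and it commutes with left multiplication by $\F$ and with right multiplication by $w$.
For $f\in\F$ and $x\notin\F$ we have $u(fx)=u(x)$ and $u(xw)=\varphi(u(x))$.
It follows that $\lambda$ is order-preserving, that $\lambda(xw)=\lambda(x)+1$, and that
\begin{align}
\lambda(fx)&=\epsilon(f)+\lambda(x),\quad \pi(fx)\approx\phi(f)+\pi(x) &&(f\in\F,\ x\in\CC), \label{eq:left}\\
\pi(xw^i)&\approx\pi(x) &&(x\notin\F,\ i\in\Z). \label{eq:right}
\end{align}
By \eqref{eq:left}, a difference $\lambda_a(x)-\lambda_a(y)$ depends only on the coset $a\F$. The same holds for $\pi_a$, up to a bounded error.

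\begin{lemma}
\label{lem:level}
Let $z\in\CC\setminus\F$.
\begin{enumerate}[(i)]
\item If $z\le x$ and $\lambda(z)=\lambda(x)$, then $x\notin\F$ and $\pi(x)\approx\pi(z)$.
\item If $z=x\wedge y$, then $\lambda(z)=\min(\lambda(x),\lambda(y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\le x$, and set $u=u(z)$ and $f=r(z)^{-1}r(x)\ge1$.

Suppose first that $u\le f$. Then $u$ divides the periodic simple element $s=f\wedge w$.
By (C3), the periodic element $s^{-1}w$ is elliptic, so $\epsilon(s)=1$.
Hence $\epsilon(f)\ge1$ and $\lambda(x)>\lambda(z)$.

Suppose now that $u\not\le f$. Since $u\le f\cdot r(x)^{-1}x$, we have $1\ne f\bs u\le r(x)^{-1}x$.
Thus $x\notin\F$, and $f\bs u$ is a vertical divisor of $u(x)$.
Theorem \ref{thm:transport} and \eqref{eq:divisor} give $\lambda(x)=\lambda(z)$ and
\[ \pi(x)\approx\phi(r(z))+\phi(f)+\hgt(f\bs u)\approx\pi(z). \]
This proves (i).
In the situation of (ii), the elements $r(z)^{-1}r(x)$ and $r(z)^{-1}r(y)$ have trivial meet.
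So $u$ fails to divide one of them, and the second case applies to $x$ or to $y$.
\end{proof}

\begin{lemma}
\label{lem:lipschitz}
\begin{enumerate}[(i)]
\item For all $a,x\in\CC$ and $s\in\Sigma$, we have $\pi_a(xs)\approx\pi_a(x)$.
\item If $\ell(x,y)\le1$ and $|\pi_a(x)-\pi_a(y)|\le R$ for $a\in\{x,y\}$, then $d(x,y)\le2R+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), assume that $a=1$. If $x$ or $xs$ lies in $\F$, use \eqref{eq:left} and the finiteness of $\Sigma$.
Otherwise, notice that $x\le xs\le xw$, so $\lambda(xs)$ equals either $\lambda(x)$ or $\lambda(xw)$.
We conclude by Lemma \ref{lem:level}(i) and \eqref{eq:right}.

For (ii), write $x^{-1}y=w^isw^j$ with $s\in\Sigma$.
If $s$ is periodic, we can take $i=0$, and then $\pi_x(y)\approx j$.
If $s$ is vertical, \eqref{eq:left} and \eqref{eq:right} give $\pi_x(y)\approx i$ and $\pi_y(x)\approx-j$.
Since $\pi_x(x)=\pi_y(y)=0$, the claim follows.
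\end{proof}

\section{Preferred paths}
\label{sec:paths}

\subsection{Projections along normal forms}

Fix $o,g\in\CC$, and set
\[ x_k=ow^k\wedge g\quad(k\in\Z),\qquad \tau_a=\lambda_a(g)-\lambda_a(o)\quad(a\in\CC). \]
Let $k_0=\inf(o^{-1}g)$ and $k_1=\sup(o^{-1}g)$.
Then $x_k=ow^k$ for $k\le k_0$, and $x_k=g$ for $k\ge k_1$.
We have $x_k\le x_{k+1}\le x_kw$, so $\ell(x_k,x_{k+1})\le1$.
Since $\ell(o,g)=k_1-k_0$, this forces $\ell(o,x_k)=k-k_0$ for $k_0\le k\le k_1$.
The integer $\tau_a$ depends only on the coset $a\F$, and $k_0\le\tau_a\le k_1$ because $\lambda_a$ is order-preserving.

\begin{proposition}
\label{prop:normal}
Suppose that $x_k\notin a\F$.
\begin{enumerate}[(i)]
\item If $k\le\tau_a$, then $o\notin a\F$ and $\pi_a(x_k)\approx\pi_a(o)$.
\item If $k\ge\tau_a$, then $g\notin a\F$ and $\pi_a(x_k)\approx\pi_a(g)$.
\end{enumerate}
In particular, $x_{\tau_a}\in a\F$ as soon as $|\pi_a(g)-\pi_a(o)|$ exceeds a uniform constant.
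\end{proposition}

\begin{proof}
By Lemma \ref{lem:level}(ii), $\lambda_a(x_k)=\min(\lambda_a(o)+k,\lambda_a(g))$.
If $k\le\tau_a$, apply Lemma \ref{lem:level}(i) to $x_k\le ow^k$ and use \eqref{eq:right}.
If $k\ge\tau_a$, apply it to $x_k\le g$.
\end{proof}

\begin{corollary}
\label{cor:behrstock}
Let $a\F\ne b\F$, and let $v\in a\F$ and $v'\in b\F$.
For every $x\in\CC$, we have $\pi_a(x)\approx\pi_a(v')$ or $\pi_b(x)\approx\pi_b(v)$.
\end{corollary}

\begin{proof}
If $o,g\in a\F$, then every $x_k$ lies in $a\F$ by Lemma \ref{lem:sublattice}, and so it avoids $b\F$.
By Proposition \ref{prop:normal}, $\pi_b$ is constant on $a\F$ up to a bounded error.

Now take $o=x$ and $g=v'$, and suppose that $|\pi_a(x)-\pi_a(v')|$ is large.
Then $x_{\tau_a}\in a\F$, so $x_{\tau_a}\notin b\F$.
Since $g\in b\F$, case (ii) of Proposition \ref{prop:normal} cannot occur for $b$ and $k=\tau_a$.
Therefore $\pi_b(x)\approx\pi_b(x_{\tau_a})\approx\pi_b(v)$.
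\end{proof}

\subsection{Construction of the paths}

\begin{definition}
For $k\in\Z$ and $a=x_k$, define
\[ y_k=\begin{cases}x_kw^{\lfloor\pi_a(o)\rfloor}&\text{if }k\le\tau_a\\ x_kw^{\lfloor\pi_a(g)\rfloor}&\text{if }k>\tau_a,\end{cases}
\qquad
z_k=\begin{cases}x_kw^{\lfloor\pi_a(o)\rfloor}&\text{if }k<\tau_a\\ x_kw^{\lfloor\pi_a(g)\rfloor}&\text{if }k\ge\tau_a.\end{cases} \]
The \emph{run at time $k$} is the sequence that goes monotonically from $y_k$ to $z_k$ in $x_k\langle w\rangle$, by steps $w^{\pm1}$.
The \emph{preferred path} $P(o,g)$ is the concatenation of the runs at times $k_0,\dots,k_1$.
\end{definition}

Since $\phi(w^i)=i$, we have $y_{k_0}=o$ and $z_{k_1}=g$.
The runs at earlier times reduce to the point $o$, and those at later times reduce to $g$.
The construction commutes with left translations.

\begin{lemma}
\label{lem:coordinates}
Let $a\in\CC$, and let $z$ be a point of the run at time $k$.
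\begin{enumerate}[(i)]
\item If $k<\tau_a$, then $\pi_a(z)\approx\pi_a(o)$. If $k>\tau_a$, then $\pi_a(z)\approx\pi_a(g)$.
\item If $k=\tau_a$, then $\pi_a(y_k)\approx\pi_a(o)$ and $\pi_a(z_k)\approx\pi_a(g)$.
Moreover, $\pi_a(y_kw^i)\approx\pi_a(y_k)+i$ if $x_k\in a\F$, and $\pi_a(y_kw^i)\approx\pi_a(y_k)$ otherwise.
\end{enumerate}
In particular, $\pi_a$ is monotone along $P(o,g)$ up to a bounded error.
\end{lemma}

\begin{proof}
If $x_k\in a\F$, this follows from the definition and \eqref{eq:left}.
Otherwise it follows from Proposition \ref{prop:normal} and \eqref{eq:right}.
\end{proof}

\begin{lemma}
\label{lem:realization}
Consecutive points of $P(o,g)$ are at distance $O(1)$.
Furthermore, for every $R$ there is an $R'$ with the following property: if $\ell(o,g)\le R$ and $|\pi_a(o)-\pi_a(g)|\le R$ for all $a$, then $d(o,g)\le R'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:coordinates}, $\pi_a(z_k)\approx\pi_a(y_{k+1})$ for all $a$.
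Since $\ell(z_k,y_{k+1})\le1$, Lemma \ref{lem:lipschitz}(ii) bounds $d(z_k,y_{k+1})$.
Under the hypotheses of the second claim, there are at most $R+1$ runs, each with at most $R+1$ steps.
\end{proof}

\begin{proposition}
\label{prop:hausdorff}
Let $s\in\Sigma$, and let $(o',g')$ be either $(o,gs)$ or $(os,g)$.
Then $P(o,g)$ and $P(o',g')$ are at Hausdorff distance $O(1)$.
\end{proposition}

\begin{proof}
We use primes for the objects associated with $(o',g')$. Since $1\le s\le w$, the following hold:
\begin{itemize}
\item $x_k\le x_k'\le x_kw$, so $\ell(x_k,x_k')\le1$ for all $k$;
\item the differences $\tau_a'-\tau_a$ either all lie in $\{0,1\}$ or all lie in $\{-1,0\}$;
\item $\pi_a(o')\approx\pi_a(o)$ and $\pi_a(g')\approx\pi_a(g)$, by Lemma \ref{lem:lipschitz}(i).
\end{itemize}
We only use the bound on $\ell$ and the last two properties, which are symmetric in the two pairs.
So it is enough to find, for each point $z$ of $P(o,g)$, a nearby point $z'$ of $P(o',g')$.

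Choose a uniform constant $R_0$ such that $|\pi_a(g)-\pi_a(o)|>R_0$ implies $x_{\tau_a}\in a\F$ and $x'_{\tau'_a}\in a\F$. Call such an element $a$ \emph{large}.
For large $a$ and $b$, the conditions $\tau_a=\tau_b$, $a\F=b\F$, and $\tau'_a=\tau'_b$ are equivalent.
By the second property, $\tau_a<\tau_b$ implies $\tau_a'\le\tau_b'$, and hence $\tau_a'<\tau_b'$.

Let $k$ be the time of $z$.
\begin{itemize}
\item Case 1: $k=\tau_b$ for some large $b$.
By Lemma \ref{lem:coordinates}(ii), the run of $P(o',g')$ at time $\tau_b'$ contains a point $z'$ with $\pi_b(z')\approx\pi_b(z)$.
\item Case 2: $k\ne\tau_b$ for all large $b$.
Take $z'=z_k'$ if the differences $\tau'_a-\tau_a$ lie in $\{0,1\}$, and $z'=y_k'$ otherwise.
\end{itemize}
In both cases, Lemma \ref{lem:coordinates} gives $\pi_a(z')\approx\pi_a(z)$ for every large $a$.
If $a$ is not large, both values are within $R_0+O(1)$ of $\pi_a(o)$.
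Finally, $\ell(z,z')\le2$. Lemma \ref{lem:realization}, applied to the pair $(z,z')$, bounds $d(z,z')$.
\end{proof}

\section{Bicombings}
\label{sec:bicombings}

\subsection{Synchronization}

Two neighboring preferred paths may have many runs of slightly different lengths.
To synchronize them, we construct a Lipschitz function that grows at a definite rate along every preferred path.

Fix an integer $K$ which is large compared with the constants of the previous sections.
A \emph{slab} is a pair $\sS=(\eta,t)$, where $t\in\R$ and $\eta=\pm\pi_a$ for some $a\in\CC$. Set
\[ \sS^-=\{x\mid\eta(x)\le t\}\ \subseteq\ \sS^+=\{x\mid\eta(x)<t+K\}. \]
A \emph{chain} from $x$ to $y$ is a sequence of slabs $\sS_1,\dots,\sS_m$ such that $x\in\sS_1^-$, $\sS_i^+\subseteq\sS_{i+1}^-$ for all $i<m$, and $y\notin\sS_m^+$. The empty chain is allowed.
Let $T(x,y)$ be the maximal length of a chain from $x$ to $y$.

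By Lemma \ref{lem:lipschitz}(i), every neighbor of a point of $\sS^-$ lies in $\sS^+$.
So, when $x$ or $y$ moves to a neighbor, a chain remains a chain after deleting its first or last slab.
Since $T(x,x)=0$, we see that $T$ is finite and $1$-Lipschitz in each variable. It is also left-invariant.

\begin{lemma}
\label{lem:gluing}
If $v_1,v_2,v_3$ occur in this order on $P(o,g)$, then
\[ T(v_1,v_3)\ge T(v_1,v_2)+T(v_2,v_3)-2. \]
\end{lemma}

\begin{proof}
Take longest chains from $v_1$ to $v_2$ and from $v_2$ to $v_3$.
When they exist, let $\sS=(\eta,t)$ be the last slab of the first chain and $\sS'=(\eta',t')$ the first slab of the second, with $\eta=\pm\pi_a$ and $\eta'=\pm\pi_b$.

The function $\eta$ increases by at least $K$ from $v_1$ to $v_2$.
By Lemma \ref{lem:coordinates}, $\eta$ is non-decreasing along the path up to a bounded error, $x_{\tau_a}\in a\F$, and $\tau_a$ is at most the time of $v_2$.
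Likewise, $\eta'$ is non-decreasing up to a bounded error, $x_{\tau_b}\in b\F$, and $\tau_b$ is at least the time of $v_2$.
In particular, $v_3\notin\sS^-$ and $v_1\in\sS'^+$.
If one of the chains is empty, it therefore suffices to delete $\sS$ or $\sS'$ from the other.

Otherwise, we claim that $\sS^-\subseteq\sS'^+$.
Let $x\in\sS^-$, so that $\eta(x)\le\eta(v_2)-K$.
If $a\F=b\F$, then $\eta$ and $\eta'$ both increase along the same run, so they carry the same sign. Hence
\[ \eta'(x)-\eta'(v_2)\approx\eta(x)-\eta(v_2)<0. \]
If $a\F\ne b\F$, then $\tau_a<\tau_b$, so $\eta(x_{\tau_b})\approx\eta(g)\ge\eta(v_2)-O(1)$.
Thus $\eta(x)$ is far from $\eta(x_{\tau_b})$, and Corollary \ref{cor:behrstock} gives
\[ \eta'(x)\approx\eta'(x_{\tau_a})\approx\eta'(o)\le\eta'(v_2)+O(1). \]
In both cases $\eta'(x)\le t'+O(1)<t'+K$, which proves the claim.
We can now delete $\sS$ and $\sS'$, and concatenate what remains into a chain from $v_1$ to $v_3$.
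\end{proof}

Define $c(x,y)=\ell(x,y)+T(x,y)$. This function is $2$-Lipschitz in each variable.

\begin{lemma}
\label{lem:clock}
If $v'$ comes $m$ steps after $v$ on $P(o,g)$, then
\[ m\le(5K+1)\,\big(c(o,v')-c(o,v)+3\big). \]
\end{lemma}

\begin{proof}
Let $e=\ell(o,v')-\ell(o,v)$ be the difference between the times of $v'$ and $v$.
Call a \emph{block} a sequence of $5K$ consecutive steps within one run, and let $b$ be the maximal number of non-overlapping blocks between $v$ and $v'$.
This part of the path meets $e+1$ runs, so $m\le5K(b+e+1)+e$.

Along a block at time $k$, the function $\pi_{x_k}$ changes by exactly $5K$. Its endpoints therefore satisfy $T\ge5$.
Cut the path from $o$ to $v'$ at $v$ and at the endpoints of the blocks, and apply Lemma \ref{lem:gluing} $2b+1$ times. We obtain
\[ T(o,v')\ge T(o,v)+5b-2(2b+1)=T(o,v)+b-2. \]
Thus $c(o,v')-c(o,v)\ge e+b-2$, and the inequality follows.
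\end{proof}

\begin{theorem}
\label{thm:crystallographic}
The group $\CC$ has a Lipschitz bicombing $\sigma$ by uniform quasi-geodesics, such that $\sigma(o,g,t)$ always lies on $P(o,g)$. In particular, $\CC$ is semihyperbolic.
\end{theorem}

\begin{proof}
For $t\le c(o,g)$, let $\sigma(o,g,t)$ be the first point $v$ of $P(o,g)$ with $c(o,v)\ge t$. For $t>c(o,g)$, let $\sigma(o,g,t)=g$.
Conditions (i) and (ii) of Definition \ref{def:bicombing} hold, because $c(o,g)\le2d(o,g)$.
By Lemma \ref{lem:realization},
\begin{equation}
\label{eq:parameter}
c(o,\sigma(o,g,t))\approx\min(t,c(o,g)).
\end{equation}
By Lemmas \ref{lem:realization} and \ref{lem:clock}, two points of $P(o,g)$ are at bounded distance whenever the values of $c(o,\cdot)$ on them are boundedly close.
This bounds the distance between $\sigma(o,g,t)$ and $\sigma(o,g,t+1)$.

Let $(o',g')$ be as in Proposition \ref{prop:hausdorff}, and choose $v'$ on $P(o',g')$ at distance $O(1)$ from $\sigma(o,g,t)$.
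Since $c$ is Lipschitz, \eqref{eq:parameter} gives $c(o',v')\approx c(o',\sigma(o',g',t))$.
So $v'$ is also at distance $O(1)$ from $\sigma(o',g',t)$. This proves condition (iii).

Finally, \eqref{eq:parameter} gives $|t-t'|\le2\,d(\sigma(o,g,t),\sigma(o,g,t'))+O(1)$ for $t,t'\le c(o,g)$, so the paths are uniform quasi-geodesics.
\end{proof}

\subsection{Retraction onto the Artin group}

Let $\mathcal T$ be the Bass--Serre tree of $\CC=G*_\D\F$.
Its vertices are the left cosets of $G$ and of $\F$, and its edges are the left cosets of $\D$.
Every simple element lies in $G$ or in $\F$.
Hence, if consecutive terms of a sequence in $\CC$ differ by a simple element or by its inverse, the corresponding edges form a connected subgraph of $\mathcal T$.

\begin{lemma}
\label{lem:GF}
If $o,g\in G$, then $P(o,g)$ is contained in $G\F$.
\end{lemma}

\begin{proof}
It is enough to show that $x_k\in G\F$ for all $k$. Suppose that $x_k\notin G$.
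In $\mathcal T$, the geodesic from the vertex $G$ to the edge $x_k\D$ starts with an edge $a\D$, where $a\in G$.
The sequence $(x_i)$ starts and ends in $G$, so there are $i<k<j$ with $x_i,x_j\in a\D\subseteq a\F$.
Then $x_k=x_iw^{k-i}\wedge x_j\in a\F$ by Lemma \ref{lem:sublattice}.
\end{proof}

\begin{lemma}
\label{lem:retraction}
There is a $G$-equivariant map $\Pi\colon G\F\to G$ which is the identity on $G$, and such that, for every $R$, the elements $\Pi(x)^{-1}\Pi(x')$ with $d(x,x')\le R$ form a finite set.
\end{lemma}

\begin{proof}
By (C5), the subgroup $Z=\langle w_2^{p_2},\dots,w_q^{p_q}\rangle$ is central in $\F$, and $\D\times Z$ has finite index in $\F$.
Choose a set $E\ni1$ of representatives of its right cosets.
Since $G\cap\F=\D$, every $x\in G\F$ has a unique expression $x=g\zeta e$ with $g\in G$, $\zeta\in Z$, and $e\in E$. Set $\Pi(x)=g$.

Let $d(x,x')\le R$. If $x'=xf$ with $f\in\F$, then $\Pi(x)^{-1}\Pi(x')=\Pi(ef)$, which takes finitely many values.
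Otherwise $x\F$ and $x'\F$ are distinct neighbors of the vertex $G$ in $\mathcal T$.
A geodesic from $x$ to $x'$ in the Cayley graph must then contain points $v\in G\cap x\F$ and $v'\in G\cap x'\F$.
Apply the previous case to $(x,v)$ and $(v',x')$, and use that $\Pi(v)^{-1}\Pi(v')=v^{-1}v'$ has length at most $R$.
\end{proof}

\begin{theorem}
\label{thm:artin}
For every affine Coxeter group $W$, the Artin group $G_W$ has a Lipschitz bicombing.
\end{theorem}

\begin{proof}
Lipschitz bicombings pass to direct products, and the Artin group of type $\tilde A_1$ is free.
So we can assume that $W$ is irreducible of rank at least two.
By Lemma \ref{lem:GF}, the map $\Pi\circ\sigma$ is defined on $G\times G\times\N$.
The inclusion $G\to\CC$ is Lipschitz, so the conditions of Definition \ref{def:bicombing} follow from Theorem \ref{thm:crystallographic} and Lemma \ref{lem:retraction}.
\end{proof}

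\section{The quantitative $K(\pi,1)$ theorem}
\label{sec:main}

Let $W$ be an affine Coxeter group of rank $n$, let $G=G_W$, and let $X$ be as in the introduction.
By \cite[Theorem 8.15]{PS}, the universal cover $\tilde X$ is contractible.
The passage from a combing to a contraction is standard (cf.\ \cite[Chapter 10]{ECH}).

\begin{theorem}
\label{thm:contraction}
There is a constant $\gamma$ such that every non-empty bounded set $B\subseteq\tilde X$ admits a homotopy $\Psi$, from a constant map to the inclusion, with
\[ d(\Psi(x,s),\Psi(x',s'))\le\gamma\,\big(d(x,x')+|s-s'|\diam B\big). \]
\end{theorem}

\begin{proof}
Fix a vertex $v_0$. For every vertex $v$, choose $g_v\in G$ with $g_vv_0$ at uniformly bounded distance from $v$.
Let $\sigma$ be a Lipschitz bicombing of $G$.
Give $\tilde X\times[0,\infty)$ the product cell structure with vertices at integer times.
Let $A$ be the union of the closed cells $\Delta\times[t,t+1]$ with $t\ge L_1(d(v_0,\Delta)+1)$.
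Here $L_1$ is so large that $\sigma(1,g_v,t)=g_v$ for all vertices $(v,t)$ of $A$.

Define $\Phi$ to be $v_0$ on $\tilde X\times\{0\}$, the projection to $\tilde X$ on $A$, and $\sigma(1,g_v,t)\,v_0$ on every other vertex $(v,t)$.
Adjacent vertices have images at uniformly bounded distance.
We extend $\Phi$ over the remaining cells by induction on the dimension.
At each stage, the maps already defined on the boundaries of cells fall into finitely many classes, up to deck transformations and affine identifications of cells.
For each class we choose one Lipschitz extension, which exists because $\tilde X$ is contractible.
The result is a Lipschitz map $\Phi\colon\tilde X\times[0,\infty)\to\tilde X$.

After a deck transformation, we can assume that $B$ is within a uniform distance of $v_0$.
Then $B\times\{t_B\}\subseteq A$ for $t_B=L_2(\diam B+1)$, with $L_2$ uniform.
The homotopy $\Psi(x,s)=\Phi(x,st_B)$ has the required property as long as $\diam B$ is at least a fixed positive constant.
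For sets of small diameter, realize $X$ as a Lipschitz neighborhood retract of a Euclidean space, retract the straight-line homotopy to a point of the image of $B$, and lift.
\end{proof}

\begin{theorem}
\label{thm:filling}
For every $k\ge1$, every integral simplicial $k$-cycle $z$ of $\tilde X$ bounds a simplicial chain of norm $O(|z|^{(k+1)/k})$.
The exponent is optimal for $1\le k\le n-1$.
If $n\ge2$, the Dehn function of $G$ is quadratic.
\end{theorem}

\begin{proof}
We use a theorem of Wenger \cite[Theorem 1.2 and Proposition 2.10]{Wen}.
In a complete metric space whose bounded sets have contractions as in Theorem \ref{thm:contraction}, every integral $k$-current $z$ without boundary bounds an integral current of mass $O(\mathbf M(z)^{(k+1)/k})$.
By the deformation theorem for simplicial complexes (see \cite[Appendix A]{BWY}), a filling of a simplicial cycle can be replaced by a simplicial filling of comparable mass.
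This gives the first claim.
Also, by Theorem \ref{thm:contraction}, a loop of length $l$ bounds an $O(l)$-Lipschitz map of the unit disk, so the Dehn function is at most quadratic.

For the lower bounds, let $G'\subseteq G$ be the preimage of the translation subgroup $\Z^n\subseteq W$. It has finite index.
The Coxeter length is additive on dominant translations, so their positive lifts define a section $\Z^n\to G'$ of the projection.
Since $\tilde X$ is contractible, there are equivariant Lipschitz maps $\R^n\to\tilde X\to\R^n$, the first of which is simplicial for a periodic triangulation, whose composition is at bounded distance from the identity.

Let $k+1\le n$. The boundary of a coordinate $(k+1)$-cube of side $R$ gives a $k$-cycle in $\tilde X$ of norm $O(R^k)$.
Map a filling of this cycle to $\R^n$, and project it to the subspace spanned by the cube.
The result covers, with degree one, every point of the cube outside a bounded neighborhood of its boundary.
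So, for large $R$, the filling has norm at least a constant times $R^{k+1}$.
For $k=1$ this is also a quadratic lower bound on the Dehn function.
\end{proof}

\end{document}
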